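\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\bw}{\mathbf w}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\title[Non-unique tangent maps]{Non-unique tangent maps for minimizing biharmonic maps into analytic targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

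\begin{document}

\maketitle
\begin{abstract}
We construct a minimizing extrinsic biharmonic map from $\R^{20}$ into a closed real analytic submanifold of Euclidean space that has a circle of distinct tangent maps at the origin. Uniqueness of tangent maps for analytic targets, which is known when a tangent map has an isolated singularity, therefore fails at general singular points. The target is algebraic, the map is the only minimizer for its own boundary values, and such examples exist in every dimension $m\ge 20$.
\end{abstract}

\section{Introduction}
In this paper we show that a minimizing biharmonic map from $\R^m$ into a closed manifold $N\subset\R^\ell$ can have more than one tangent map at a point, even when $N$ is real analytic. The example combines two phenomena near a non-isolated singularity. Homogeneous solutions can concentrate toward their singular set, and solutions of a fourth order equation can oscillate as they approach that set.

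Much is known about the size of the singular set. Chang, L.~Wang and Yang \cite{CWY}, for spheres, and C.~Wang \cite{Wang}, for general targets, proved that a stationary biharmonic map is smooth off an $\mathcal H^{m-4}$-null set. For minimizers the singular set has dimension at most $m-5$, by Hong and C.~Wang \cite{HW} for spheres and by Scheven \cite{Scheven} in general. Breiner and Lamm \cite{BL} made this bound effective through the quantitative stratification of Cheeger and Naber \cite{CN}. Guo, Jiang, Xiang and Zheng \cite{GJXZ}, following Naber and Valtorta \cite{NV}, then obtained the endpoint estimates and the rectifiability of the strata. The starting point of \cite{BL,GJXZ} is that the map is close to some homogeneous map at all but boundedly many dyadic scales about a point. These works leave open whether that homogeneous map settles down as the scale tends to zero, that is, whether a singularity has a well-defined model.

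For minimizing harmonic maps into analytic targets, Simon \cite{Simon1} proved that a tangent map with an isolated singularity is unique. White \cite{White} showed that this fails for targets that are only smooth. Chen and Yin \cite{CY} proved the biharmonic version of Simon's theorem: for a minimizer,
\begin{equation}\label{known}
\left.\begin{array}{c}N\text{ is analytic, and}\\ \text{a tangent map is smooth off }0\end{array}\right\}
\ \Longrightarrow\ \text{that tangent map is unique.}
\end{equation}
In particular, tangent maps into analytic targets are unique when $m=5$. The central remaining question is whether the second hypothesis can be removed. The results of \cite{Simon2,NV,GJXZ} determine, at almost every point of a stratum, a plane along which all tangent maps are invariant, but they do not determine the tangent map. To our knowledge, no counterexample with an analytic target was known for either energy. The recent examples of stationary harmonic maps in \cite{JLY,LW} address other questions: the first has a large singular set, and the second has a unique but non-stationary tangent map.

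Our main result, Theorem \ref{main}, shows that the second hypothesis in \eqref{known} cannot be removed. We find a real analytic $N$, diffeomorphic to $\T^3\times\Sph^9\times\Sph^9$, and a minimizing biharmonic map $u:\R^{20}\to N$ whose rescalings $u(\rho\,\cdot)$ wind infinitely often around a circle of tangent maps as $\rho\to0$. The angle grows like $\log\log(1/\rho)$. Corollary \ref{higher} extends the example to all $m\ge20$.

As in \cite{White}, the winding comes from a gradient flow along a spiral valley, of the kind described in \cite{PdM}. White builds a non-analytic potential into the target. Here the target is analytic, and the equation itself produces the potential. Lemma \ref{front} gives an exact family of homogeneous solutions with a transition layer at angular distance about $e^{-\sigma}$ from the singular set. Lemma \ref{osc} gives a further homogeneous solution that behaves like a complex power of that distance. (Such powers are classical for fourth order equations; see \cite{Moffatt}.) A weak polynomial coupling lets the layer sample the oscillation. By Proposition \ref{landscape}, the resulting potential for $\sigma$ and an angle $\theta$ has the form $e^{-A\sigma}(c_0-\cos(\theta-2s_2\sigma))$, with $s_2>0$. We then construct an exact solution that follows its valley. Minimality comes from a Rellich inequality, in the manner of the arguments for the equator map in \cite{JK,HT}.

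The mechanism uses the order of the equation, since the characteristic exponents at a stable harmonic cone are real. We do not settle the question for harmonic maps, nor for biharmonic maps with $6\le m\le19$.

\section{Background and Definitions}
A map $u\in W^{2,2}_{\rm loc}(\R^m,N)$ is \emph{minimizing biharmonic} if
\[
\int_{\R^m}\big(|\Delta w|^2-|\Delta u|^2\big)\ge0
\]
for every $w\in W^{2,2}_{\rm loc}(\R^m,N)$ that agrees with $u$ outside a compact set. Where $u$ is smooth, the Euler--Lagrange equation reads $\Delta^2u\perp T_uN$. A \emph{tangent map} of $u$ at $0$ is an $L^2_{\rm loc}$ limit of $u(\rho_i\,\cdot)$ with $\rho_i\to0$.

We write $z=(x,y)\in\R^{10}\times\R^{10}$, $\Sigma=\{x=0\}\cup\{y=0\}$ and $\Omega=\R^{20}\setminus\Sigma$. On $\Omega$ put $\hat x=x/|x|$, $\hat y=y/|y|$ and
\[
X=|x|^{-2},\quad Y=|y|^{-2},\quad r=(X+Y)^{-1/2},\quad \varrho=e^{-\tau}=\frac{|x|}{|y|},\quad t=-\log|z|.
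\]
Then $r$ is comparable to $\dist(z,\Sigma)$, and $|\nabla\tau|=1/r$. Fix a unit vector $z_*$ with $\tau(z_*)=0$. A function is \emph{invariant} if it depends only on $|x|$ and $|y|$, and \emph{homogeneous} if it depends only on $z/|z|$. The letter $C$ denotes absolute constants.

\begin{defn}
Let $[f]_k(z)$ be the $C^{k,1/2}(B_{1/4})$ norm of $f(z+r(z)\,\cdot)$. For a positive weight $\varpi$ on $\Omega$, set
\[
\|f\|_{0,\varpi}=\sup\frac{r^4[f]_0}{\varpi},\qquad
\|p\|_{1,\varpi}=\sup\frac{r[\nabla p]_3}{\varpi},\qquad
\|p\|_{2,\varpi}=\|p\|_{1,\varpi}+\sup\frac{|p|}{(1+\varrho)\varpi}.
\]
We omit $\varpi$ when $\varpi=1$. The only other weights we use are $\varpi=e^{\nu|t-t_*|}$, where $t_*\in\R$ and $\nu>0$ is the absolute constant of Lemma \ref{linear}.
\end{defn}

Our target will be the image of a map of the following type.

\begin{defn}
Let $\T=\R/2\pi\mathbb Z$. A map $\Psi$ on $\T^k\times\Sph^9\times\Sph^9$ is \emph{admissible} if, up to the order of its components,
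\[
\Psi(q,\sa,\sbb)=\big(Z_0(q),\,Z_1(q)\otimes\sa,\,Z_2(q)\otimes\sbb,\,Z_3(q)\otimes\sa\otimes\sbb\big),
\]
where the $Z_i$ are vector valued trigonometric polynomials.
\end{defn}

Let $q$ be invariant and $u=\Psi(q,\hat x,\hat y)$. On the $i$th component of $u$, the Laplacian acts on the coefficient $Z_i\circ q$ as $\Delta_i=\Delta-U_i$, where
\[
U_0=0,\qquad U_1=9X,\qquad U_2=9Y,\qquad U_3=9(X+Y).
\]
For fixed $z\in\Omega$, consider the following function of $q'\in\T^k$:
\begin{equation}\label{gdef}
g(q')=\Delta^2u(z)\cdot\Psi(q',\hat x,\hat y)=\sum_{i=0}^3 Z_i(q')\cdot\Delta_i^2(Z_i\circ q)(z).
\end{equation}
The vector $\Delta^2u$ is always orthogonal to the derivatives of $\Psi$ in $\sa$ and $\sbb$. So if $\Psi$ is an embedding, the Euler--Lagrange equation is $\nabla g(q(z))=0$. Concatenating admissible maps adds their functions $g$.

For a small $\delta>0$ put $\beta=2+1944\delta$, $\gamma=1080\delta$ and
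\[
\cT p=\Delta^2p-\Div\big((\beta|\nabla p|^2+\gamma r^{-2})\nabla p\big).
\]
By a \emph{force} we mean an expression $P(p)=P_1(p)X^2+P_2(p)XY+P_3(p)Y^2$, where the $P_i$ are real trigonometric polynomials with mean zero and degree at most $4$. Every force is realized exactly by an admissible map.

\begin{lem}\label{block}
For every force $P$ there is an admissible map $\Psi^P$, with $k=1$ and $Z_0(p)=\sqrt{1-90\delta}\,e^{ip}$, such that for every invariant function $p$
\[
g'(p)=\cT p+P(p).
\]
If $\|p\|_1\le1$, then $|g''(p')-P'(p')|\le C(\delta+\|p\|_1)r^{-4}$ for all $p'\in\T$.
\end{lem}
\begin{proof}
The functions $V_i=\Delta_i^21$ are
\[
V_1=189X^2,\qquad V_2=189Y^2,\qquad V_3=189(X^2+Y^2)+162XY.
\]
Let $\Gamma(p)=(e^{ijp})_{j=1}^4\in\R^8$. We can write $P=\sum_{i=1}^3w_i'V_i$, where $w_i=\mathsf w_i\cdot\Gamma$ and $\mathsf w_i\in\R^8$. Choose $M$ with $\delta M^2>|\mathsf w_i|^2$ for each $i$, and set
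\[
Z_i=\Big(M+\frac{w_i}M,\ \Big(\delta I-\frac{\mathsf w_i\otimes\mathsf w_i}{M^2}\Big)^{1/2}\Gamma\Big),\qquad i=1,2,3.
\]
Then $Z_i(p')\cdot Z_i(p)=M^2+w_i(p')+w_i(p)+\delta\,\Gamma(p')\cdot\Gamma(p)$. Up to terms independent of $p'$, it follows that
\[
g(p')=\sum_{i=1}^3\big(w_i(p')V_i+\delta\,\Gamma(p')\cdot\Delta_i^2\Gamma(p)\big)+(1-90\delta)\,e^{ip'}\cdot\Delta^2e^{ip}.
\]
This gives the bound on $g''$. Next, $|(\Delta-U)e^{ijp}|^2=j^2(\Delta p)^2+(j^2|\nabla p|^2+U)^2$ for any function $U$. Taking the first variation in $p$ gives
\[
(ij\,e^{ijp})\cdot(\Delta-U)^2e^{ijp}=j^2\Delta^2p-2\Div\big((j^4|\nabla p|^2+j^2U)\nabla p\big).
\]
Now sum, using $\sum j^2=30$, $\sum j^4=354$ and $U_1+U_2+U_3=18r^{-2}$.
\end{proof}

We need to invert two linear operators. The second is handled through the second order operator $\cD=|x|^2\Delta-2x\cdot\nabla_x$. Since $\cD(|x|^af(y))=a(a+6)|x|^af+|x|^{a+2}\Delta f$, a direct computation gives, on invariant functions,
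\begin{gather}
|x|^4\Delta^2+65=\cD^2-16\cD+65=(8+i-\cD)(8-i-\cD),\label{factor}\\
\cD\varrho^a=a(a+6)\varrho^a-a(8-a)\varrho^{a+2}.\label{powers}
\end{gather}

\begin{lem}\label{linear}
There are $\nu>0$ and linear operators $\cG_1,\cG_2$, defined on invariant functions with $\|f\|_0<\infty$, such that $\cG_if$ is invariant,
\[
\Delta^2\cG_1f=f,\qquad \cG_1f(z_*)=0,\qquad(\Delta^2+65X^2)\cG_2f=f\quad\text{in }\Omega,
\]
and $\|\cG_if\|_{i,\varpi}\le C\|f\|_{0,\varpi}$. The operator $\cG_2$ takes functions homogeneous of degree $-4$ to homogeneous functions. If $\|f_j\|_0$ is bounded and $f_j\to f$ pointwise, then $\cG_if_j\to\cG_if$ pointwise.
\end{lem}
\begin{proof}
Let $c|z|^{-16}$ be the fundamental solution of $\Delta^2$, and put
\[
\cG_1f(z)=c\int\big(|z-z'|^{-16}-|z_*-z'|^{-16}\big)f(z')\,dz'.
\]
Integrating first in $y'$ gives $\int|z-z'|^{-17}|x'|^{-4}dz'=C|x|^{-1}$, and the same holds with $x$ and $y$ exchanged. Treating the regions $|z'|<|z|/2$ and $|z'|>2|z|$ separately, we obtain for $\nu\le1/2$
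\begin{equation}\label{grad}
r|\nabla\cG_1f|\le C\varpi\sup\big(\varpi^{-1}r^4|f|\big).
\end{equation}
Interior Schauder estimates on balls of radius comparable to $r$ give the bound for $\cG_1$.

For $\operatorname{Re}\lambda=8$ let $R_\lambda=\int_0^\infty e^{-\lambda\mu}e^{\mu\cD}d\mu$. Here $e^{\mu\cD}$ is the minimal heat semigroup on $\Omega$, the increasing limit of the Dirichlet semigroups of relatively compact subdomains. It commutes with dilations and with rotations in $x$ and in $y$. Suppose that $h$ is locally H\"older and $|h|\le(8-\cD)\mathsf m$ for a smooth $\mathsf m>0$. By the maximum principle on these subdomains, $|R_\lambda h|\le R_8|h|\le\mathsf m$, and $(\lambda-\cD)R_\lambda h=h$.

By \eqref{powers},
\begin{align*}
(8-\cD)(1+\varrho^2)&=8-8\varrho^2+12\varrho^4\ge(1+\varrho^2)^2=|x|^4r^{-4},\\
(8-\cD)(1+\varrho)&=8+\varrho+7\varrho^3\ge1+\varrho^2.
\end{align*}
If $\mathsf m$ is homogeneous and $|a|\le1$, then $\cD(|z|^a\mathsf m)=|z|^a(\cD\mathsf m+O(a)\mathsf m)$. For small $\nu$, both inequalities therefore persist, up to a factor $2$, when the barriers and the right hand sides are multiplied by $|z|^{\pm\nu}$. Hence
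\[
\xi=\cG_2f:=\operatorname{Re}R_{8+i}R_{8-i}(|x|^4f)
\]
satisfies $|\xi|\le C(1+\varrho)\varpi\|f\|_{0,\varpi}$. It solves the required equation by \eqref{factor}.

It remains to estimate the derivatives of $\xi$. The function $\tilde f=f-65X^2\xi$ satisfies $r^4|\tilde f|\le C\varpi\|f\|_{0,\varpi}$. The difference $\xi-\cG_1\tilde f$ is biharmonic in $\Omega$ and of size $O(1+\varrho+|\tau|+|t|)$. Since $\Sigma$ has codimension $10$, it extends to an entire biharmonic function. Its $L^1$ averages on large balls grow at most logarithmically, so it is constant. Thus \eqref{grad} bounds $\nabla\xi$, and Schauder estimates bound the higher derivatives. The last assertion follows from dominated convergence.
\end{proof}

\section{Homogeneous Solutions}
In this section we find a two parameter family of homogeneous solutions, and a polynomial whose average over these solutions has a spiral valley. Let
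\[
\Phi(\chi)=2\arctan e^{\delta\chi},\qquad P^v(v)=65\sin v\,X^2-\delta\cos v\,XY.
\]
Note that $\Phi'=\delta\sin\Phi$ and $0<\sin\Phi(\chi)\le2e^{-\delta|\chi|}$.

\begin{prop}\label{landscape}
For all sufficiently small $\delta$ there are a force $P^\phi$, an invariant homogeneous function $v_0$, and numbers $s_1\in(1,2)$ and $s_2>0$ with the following properties.
\begin{enumerate}
\item For each $a=(\sigma,\theta)\in\R^2$, the triple $q^a=(\Phi(\tau-\sigma),\theta,v_0)$ solves
\[
\cT\phi+P^\phi(\phi)=0,\qquad\cT\theta=0,\qquad\cT v+P^v(v)=0.
\]
\item Put $A=100s_1+6$ and fix an integer $K$ with $\delta(K-4)\ge A$. For every $c_0\in\R$ there is a trigonometric polynomial
\[
W(\phi,\theta,v)=h(\phi,\theta)\sin^K\phi\,\sin^{100}v
\]
such that, as $\sigma\to\infty$ and uniformly in $\theta$,
\[
F(\sigma,\theta):=\int_{\Sph^{19}}W(q^a)X^2=e^{-A\sigma}\big(c_0-\cos(\theta-2s_2\sigma)\big)+o(e^{-A\sigma}).
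\]
The expansion may be differentiated once in $\sigma$ or $\theta$, with the same error.
\end{enumerate}
\end{prop}

We treat $\phi$ and $v$ separately. For later use, we allow the position $\sigma$ of the layer to be a function.

\begin{lem}\label{front}
There is a force $P^\phi$, with coefficients of size $O(\delta)$, such that for every invariant function $\sigma$ the function $\phi=\Phi(\tau-\sigma)$ satisfies
\[
\cT\phi+P^\phi(\phi)=-\delta\sin\phi\,\big(\Delta^2\sigma-\cN_1(\sigma)\big).
\]
Here $\|\cN_1(\sigma)\|_{0,\varpi}\le C\delta\|\sigma\|_{1,\varpi}$ whenever $\|\sigma\|_1\le1$.
\end{lem}
\begin{proof}
For $f=f(\tau)$, both $\Delta(X^aY^bf)$ and $\Div(X^aY^bf\nabla\tau)$ have the form $X^aY^b(XD_1f+YD_2f)$, where $D_1,D_2$ are differential operators in $\tau$ with constant coefficients. Also $|\nabla\tau|^2=X+Y$. So for constant $\sigma$, the function $\cT\phi$ is a combination of $X^2$, $XY$ and $Y^2$ whose coefficients are fixed linear combinations of
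\[
\Phi',\quad\Phi'',\quad\Phi''',\quad\Phi'''',\quad(\Phi')^3,\quad(\Phi')^2\Phi''.
\]
Each of these is an odd trigonometric polynomial in $\Phi$, of degree at most $4$ and size $O(\delta)$. Thus $\cT\phi=-P^\phi(\phi)$ for a force $P^\phi$ that does not depend on the constant $\sigma$.

For a general function $\chi$ and $\phi=\Phi(\chi)$, the chain rule gives
\[
\frac{\cT\phi}{\delta\sin\phi}=\Delta^2\chi-\gamma\Div(r^{-2}\nabla\chi)+\delta\,\mathcal B(\phi;\chi).
\]
Here $\mathcal B$ is a polynomial in $r^{-2},\nabla\chi,\nabla^2\chi,\nabla^3\chi$ of total weight $4$. Its coefficients are trigonometric polynomials in $\phi$, bounded uniformly in $\delta$. By the first step, the right hand side with $\chi=\tau$ equals $-P^\phi(\phi)/(\delta\sin\phi)$ at every point and for every value $\phi\in(0,\pi)$. Subtracting this identity proves the lemma with
\[
\cN_1(\sigma)=\gamma\Div(r^{-2}\nabla\sigma)+\delta\big(\mathcal B(\phi;\tau-\sigma)-\mathcal B(\phi;\tau)\big).\qedhere
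\]
\end{proof}

Next put
\[
\cN_2(p)=\Delta^2p-\cT p,\qquad\cN_3(v)=\cN_2(v)+65(v-\sin v)X^2+\delta\cos v\,XY,
\]
so that $\cT v+P^v(v)=(\Delta^2+65X^2)v-\cN_3(v)$. The functions $r^4X^2(1+\varrho)^3$ and $r^4XY(1+\varrho)$ are bounded. Therefore, if $\|p\|_1$, $\|v\|_2$ and $\|v'\|_2$ are at most $\sqrt\delta$,
\begin{equation}\label{lip}
\|\cN_2(p)\|_{0,\varpi}\le C\delta\|p\|_{1,\varpi},\qquad
\|\cN_3(v)-\cN_3(v')\|_{0,\varpi}\le C\delta\|v-v'\|_{2,\varpi}.
\end{equation}

\begin{lem}\label{osc}
For small $\delta$ there is an invariant homogeneous solution $v_0$ of $\cT v+P^v(v)=0$ with $\|v_0\|_2\le C\delta$ and
\begin{equation}\label{asym}
|v_0-\operatorname{Re}(b\varrho^s)|\le C\delta\varrho^2\qquad\text{for }\varrho\le1.
\end{equation}
Here $s=s_1+is_2$, with $1<s_1<2$ and $s_2>0$, and $b$ is a nonzero complex number.
\end{lem}
\begin{proof}
We have $\cN_3(0)=\delta XY$. By \eqref{lip} and Lemma \ref{linear}, the map $v\mapsto\cG_2\cN_3(v)$ is a contraction of the set of invariant homogeneous functions with $\|v\|_2\le\sqrt\delta$. Its fixed point $v_0$ satisfies $\|v_0\|_2\le C\delta$, and $v_0/\delta\to v_1:=\cG_2(XY)$ as $\delta\to0$.

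Regard $v_0$ as a function of $\varrho\le1$. Put $\partial=\varrho\,\partial_\varrho$ and $\mathbf v=(v_0,\partial v_0,\partial^2v_0,\partial^3v_0)$. Multiply the equation by $|x|^4$ and use \eqref{factor}, \eqref{powers} and the bound $|\partial^jv_0|\le C\delta$ for $j\le4$. This gives
\[
\Pi(\partial)v_0=\mathcal R,\qquad|\mathcal R|\le C\delta\varrho^2+C|\mathbf v|^3,
\]
where
\[
\Pi(s)=s^2(s+6)^2-(16+\gamma)s(s+6)+65.
\]
For $\gamma=0$ the roots of $\Pi$ are $-3\pm\sqrt{17\pm i}$, with real parts close to $1.12$ and $-7.12$. For small $\delta$, the polynomial $\Pi$ thus has two non-real roots $s,\bar s$ with $1.1<s_1<1.2$, and two roots with real part less than $-7$. As $\mathbf v$ is bounded, variation of constants yields
\[
|\mathbf v(\varrho)|\le C\delta\varrho+C\int_0^1\min\Big(\frac{\varrho}{\varrho'},\frac{\varrho'}{\varrho}\Big)^{1.1}|\mathbf v(\varrho')|^3\frac{d\varrho'}{\varrho'}.
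\]
Since $|\mathbf v|^2\le C\delta^2$, the integral can be absorbed in $\sup|\mathbf v|/(\varrho+\varepsilon)$, uniformly in $\varepsilon>0$. Hence $|\mathbf v|\le C\delta\varrho$ and $|\mathcal R|\le C\delta\varrho^2$. A second use of variation of constants gives \eqref{asym} for some $b\in\mathbb C$.

Suppose that $b=0$ along a sequence $\delta\to0$. Then $v_1=O(\varrho^2)$ as $\varrho\to0$. By \eqref{factor}, the function $V=(8-i-\cD)v_1$ solves
\begin{equation}\label{second}
(8+i-\cD)V=\varrho^2.
\end{equation}
Moreover $V=O(\varrho^2)$ as $\varrho\to0$, by interior estimates, and as $\varrho\to\infty$, because $\|v_1\|_2<\infty$.

On the other hand, \eqref{powers} shows that \eqref{second} has the polynomial solution $V_*=\sum_{j=1}^4a_j\varrho^{2j}$, where
\[
a_1=\frac1{i-8},\qquad a_{j+1}=-\frac{2j(8-2j)\,a_j}{8+i-(2j+2)(2j+8)}.
\]
In particular $a_4\ne0$. The homogeneous equation has a regular singular point at $\varrho=0$, with exponents $-3\pm\sqrt{17+i}$. Both have real part less than $2$, and $V-V_*=O(\varrho^2)$, so $V=V_*$. But $V_*$ grows like $\varrho^8$ at infinity, a contradiction.
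\end{proof}

\begin{proof}[Proof of Proposition \ref{landscape}]
Part (1) is contained in Lemmas \ref{front} and \ref{osc}. On $\Sph^{19}$, invariant functions are integrated against $c|x|^{10}|y|^{10}d\tau$ for some $c>0$. Hence
\[
F(\sigma,\theta)=\int_\R h(\Phi(\chi),\theta)\sin^K\Phi(\chi)\,k(\chi+\sigma)\,d\chi,\qquad k(\tau)=c|x|^6|y|^{10}\sin^{100}v_0.
\]
By \eqref{asym}, $e^{A\tau}k(\tau)$ is bounded on $\R$, and as $\tau\to\infty$
\[
e^{A\tau}k(\tau)=c\big(\operatorname{Re}(be^{-is_2\tau})\big)^{100}+o(1)=\sum_{|j|\le50}k_je^{2ijs_2\tau}+o(1).
\]
Every $k_j$ is nonzero because $b\neq0$. Since $\delta K>A$, dominated convergence gives
\[
e^{A\sigma}F=\sum_{|j|\le50}k_je^{2ijs_2\sigma}\int_\R h(\Phi,\theta)\sin^K\Phi\;e^{(2ijs_2-A)\chi}\,d\chi+o(1).
\]
The same argument applies to $\partial_\theta F$, and to $\partial_\sigma F$ after the derivative is moved onto $h\sin^K\Phi$.

Take $h=h_0+h_1\cos\theta+h_2\sin\theta$, where the $h_l$ are real polynomials in $\cos\phi$. The moments
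\[
\int_\R h_l\sin^K\Phi\;e^{(2ijs_2-A)\chi}\,d\chi,\qquad 0\le j\le50,
\]
can be prescribed freely, provided the one with $j=0$ is real. Otherwise there would be a nonzero real trigonometric polynomial $Q$ such that the finite measure $Q(2s_2\chi)\sin^K\Phi\,e^{-A\chi}d\chi$ annihilates all polynomials in $\cos\Phi$. This is impossible by the Weierstrass theorem, as $\cos\Phi$ maps $\R$ diffeomorphically onto $(-1,1)$. We may therefore arrange that $h_0$, $h_1$ and $h_2$ contribute $c_0$, $-\cos2s_2\sigma$ and $-\sin2s_2\sigma$ respectively.
\end{proof}

\section{Non-uniqueness Results}
We now couple the three equations of Proposition \ref{landscape} through $W$ and obtain our main result.

\begin{thm}\label{main}
There are a closed real analytic submanifold $N\subset\R^\ell$, a minimizing biharmonic map $u:\R^{20}\to N$, and pairwise distinct homogeneous maps $u_\vartheta:\R^{20}\to N$, $\vartheta\in\T$, such that
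\[
\|u(\rho\,\cdot)-u_{\vartheta(\rho)}\|_{W^{2,2}(B_1)}\to0\qquad\text{as }\rho\to0.
\]
Here $\vartheta(\rho)$ is a continuous real function with $\vartheta(\rho)=c\log\log(1/\rho)+O(1)$ for some $c>0$. In particular, every $u_\vartheta$ is a tangent map of $u$ at the origin.

The manifold $N$ is real algebraic and diffeomorphic to $\T^3\times\Sph^9\times\Sph^9$. The singular set of $u$ is $\Sigma$, and on every ball $u$ is the only minimizer for its boundary values.
\end{thm}

\begin{cor}\label{higher}
For every $m\ge20$ there is a minimizing biharmonic map from $\R^m$ into the same $N$ whose tangent maps are non-unique at every point of an $(m-20)$-plane.
\end{cor}

\begin{rem}
Let $d_j$ be the increment of the monotone density of \cite{CWY,BL} between the radii $2^{-j-1}$ and $2^{-j}$ about the origin. It controls the integral of $|z\cdot\nabla u|^2|z|^{-20}$ over the corresponding annulus. Quantitative stratification uses the bound $\sum d_j<\infty$. The \L ojasiewicz--Simon inequality behind \eqref{known} improves this to $\sum d_j^{1/2}<\infty$. For our map the latter sum diverges, since otherwise $u(\rho\,\cdot)$ would converge in $L^2(\Sph^{19})$.
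\end{rem}

The proof has three steps. We solve the coupled system with pointwise estimates, show that the solution is minimizing, and then follow $\sigma$ and $\theta$ as $t\to\infty$.

\subsection{The target and an exact solution}
Fix $\delta$ so small that Section 3 applies and that the terms $C\delta$ below, with absolute $C$, are as small as required. Set
\[
\alpha=\theta-2s_2\sigma,\qquad G(\alpha)=A(\cos\alpha-c_0)-2s_2\sin\alpha.
\]
The derivative $G'$ does not depend on $c_0$, and $G'(0)<0$. Choose a compact interval $I\subset(-1,0)$ on which $G'<0$, and then choose $c_0$ so that $G$ vanishes at the midpoint of $I$. Let $W$ be given by Proposition \ref{landscape}. Then
\begin{equation}\label{gradF}
\partial_\theta F=e^{-A\sigma}\big(\sin\alpha+o(1)\big),\qquad\partial_\sigma F=e^{-A\sigma}\big(G(\alpha)+o(1)\big).
\end{equation}
From now on $C'$ denotes constants that depend only on $\delta$ and $W$.

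For a small $\kappa>0$ and a large $L$, and with $q=(\phi,\theta,v)\in\T^3$, define
\[
\Psi(q,\sa,\sbb)=\Big(\Psi^{P^\phi}(\phi,\sa,\sbb),\ \Psi^{0}(\theta,\sa,\sbb),\ \Psi^{P^v}(v,\sa,\sbb),\ (1+\kappa W(q))\sa,\ L\sa,\ L\sbb\Big).
\]
Its image $N$ is the graph of a polynomial map over a product of three round circles and two round spheres. Thus $\Psi$ is an embedding, and $N$ is a nonsingular compact real algebraic manifold.

By \eqref{gdef} and Lemma \ref{block}, the map $u=\Psi(q,\hat x,\hat y)$ is biharmonic in $\Omega$ exactly when
\begin{equation}\label{system}
\cT\phi+P^\phi(\phi)=-\cC_\phi,\qquad\cT\theta=-\cC_\theta,\qquad\cT v+P^v(v)=-\cC_v,
\end{equation}
where
\[
(\cC_\phi,\cC_\theta,\cC_v)=\kappa\,(\nabla W)(q)\,\big(189X^2+\kappa\Delta_1^2(W\circ q)\big).
\]
We look for $q=(\Phi(\tau-\sigma),\theta,v_0+\xi)$, where $\bw=(\sigma,\theta,\xi)$ is a triple of invariant functions. By Lemmas \ref{front} and \ref{osc}, the system becomes
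\begin{equation}\label{reduced}
\begin{aligned}
\Delta^2\sigma&=\cN_1(\sigma)+\cC_\phi/(\delta\sin\phi),\\
\Delta^2\theta&=\cN_2(\theta)-\cC_\theta,\\
(\Delta^2+65X^2)\xi&=\cN_3(v_0+\xi)-\cN_3(v_0)-\cC_v.
\end{aligned}
\end{equation}
Write $\|\bw\|_\varpi=\|\sigma\|_{1,\varpi}+\|\theta\|_{1,\varpi}+\|\xi\|_{2,\varpi}$ and
\[
\bar\sigma(t)=\sigma(e^{-t}z_*),\qquad\bar\theta(t)=\theta(e^{-t}z_*),\qquad\eta(t)=\exp\big(-\tfrac45A\,\bar\sigma(t)_+\big).
\]
Since $|\nabla\tau|=1/r$ and $r(z_*)=1/2$, on the sphere $|z|=e^{-t}$ we have
\begin{equation}\label{osci}
|\sigma-\bar\sigma(t)|\le|\tau|\sup_{|z|=e^{-t}}r|\nabla\sigma|,\qquad|\bar\sigma'(t)|\le2\sup_{|z|=e^{-t}}r|\nabla\sigma|.
\end{equation}
The same inequalities hold for $\theta$ and $\xi$.

\begin{lem}\label{exist}
If $\kappa$ is small enough, then for every $(\sigma_0,\theta_0)\in\R^2$ the system \eqref{reduced} has a solution on $\Omega$ with $\bar\sigma(0)=\sigma_0$, $\bar\theta(0)=\theta_0$ and $\|\bw\|\le\sqrt\kappa$. It satisfies
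\begin{equation}\label{decay}
\frac{|\xi|}{1+\varrho}+\sum_{j=1}^4r^j|\nabla^j\bw|\le C'\eta(t)\qquad\text{in }\Omega.
\end{equation}
\end{lem}
\begin{proof}
Let $\mathcal K$ be the set of invariant triples with the given values $\bar\sigma(0),\bar\theta(0)$ and with $\|\bw\|\le\sqrt\kappa$. It is convex, and compact in $C^4_{\rm loc}(\Omega)$. If $f_1,f_2,f_3$ denote the right hand sides of \eqref{reduced}, define
\[
\mathcal S(\bw)=(\sigma_0+\cG_1f_1,\ \theta_0+\cG_1f_2,\ \cG_2f_3).
\]
By Lemmas \ref{linear} and \ref{front} and by \eqref{lip}, the $\cN$ terms contribute at most $C\delta\|\bw\|_\varpi\le\frac14\|\bw\|_\varpi$ to $\|\mathcal S(\bw)\|_\varpi$.

Let $\tilde\cC=(\cC_\phi/(\delta\sin\phi),\cC_\theta,\cC_v)$. The quotient $\partial_\phi W/\sin\phi$ is a trigonometric polynomial, so $\|\tilde\cC\|_0\le C'\kappa$ on $\mathcal K$. Hence $\mathcal S$ maps $\mathcal K$ into itself for small $\kappa$. It is continuous by the last assertion of Lemma \ref{linear} and the compactness of $\mathcal K$. The Schauder--Tychonoff theorem gives a fixed point.

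We claim that for every $t_*$, with $\varpi=e^{\nu|t-t_*|}$,
\begin{equation}\label{coupling}
r^4[\tilde\cC]_0\le C'\kappa\big(\eta(t)+\varpi\|\xi\|_{2,\varpi}\big).
\end{equation}
This is already known where $\bar\sigma(t)\le0$, so assume $\bar\sigma(t)>0$. The function $W$ and its derivatives up to order four, as well as $\partial_\phi W/\sin\phi$ and its first derivatives, are bounded by $C'|\sin\phi|^{K-4}|\sin v|^{96}$. By \eqref{asym}, $|\sin v_0|\le C'e^{-s_1\tau_+}$. Since $96s_1\ge\frac9{10}A$ and $\delta(K-4)\ge A$,
\begin{equation}\label{Wsmall}
|\sin\phi|^{K-4}|\sin v|^{96}\le C'e^{-\frac9{10}A(|\tau-\sigma|+\tau_+)}+C'e^{-A|\tau-\sigma|}|\xi|.
\end{equation}
By \eqref{osci}, $\sigma\ge\bar\sigma(t)-\sqrt\kappa\,|\tau|$. It follows that
\[
(1+\sqrt\kappa)\big(|\tau-\sigma|+\tau_+\big)\ge\bar\sigma(t),\qquad\text{and}\qquad|\tau-\sigma|\ge\tfrac12|\tau|\ \text{ if }\tau<0.
\]
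The first term in \eqref{Wsmall} is thus at most $C'\eta(t)$, and the second is at most $C'|\xi|/(1+\varrho)$. The quantities $\tau$, $\sigma$ and $t$ vary by a bounded amount on $B_{r(z)/4}(z)$, so \eqref{coupling} follows.

If $2A\sqrt\kappa\le\nu$, then \eqref{osci} gives $\eta(t)\le\eta(t_*)\varpi$. The fixed point therefore satisfies
\[
\|\bw\|_\varpi\le\tfrac14\|\bw\|_\varpi+C'\kappa\big(\eta(t_*)+\|\bw\|_\varpi\big).
\]
As $\|\bw\|_\varpi\le\|\bw\|<\infty$, we conclude that $\|\bw\|_\varpi\le\eta(t_*)$ for small $\kappa$. Evaluating at $t=t_*$ proves \eqref{decay}.
\end{proof}

For any such solution, $u=\Psi(q,\hat x,\hat y)$ is a $C^{4,1/2}$ biharmonic map in $\Omega$, and hence is smooth there. It is discontinuous on $\Sigma$ because of its last two components. Moreover $r^j|\nabla^ju|$ is bounded for $j\le4$. As $\Sigma$ has codimension $10$, it follows that $u\in W^{4,2}_{\rm loc}(\R^{20})$.

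\subsection{Minimality}
The competitors in the next lemma are not assumed to have any symmetry.

\begin{lem}\label{minimal}
If $\kappa$ is small and $L$ is large, then every map $u$ given by Lemma \ref{exist} satisfies
\[
\int\big(|\Delta w|^2-|\Delta u|^2\big)\ge15\int(X^2+Y^2)|w-u|^2
\]
for all $w\in W^{2,2}_{\rm loc}(\R^{20},N)$ that agree with $u$ outside a compact set. The same holds on $\R^m$, $m>20$, when $u$ is extended independently of the additional variables.
\end{lem}
\begin{proof}
The left hand side equals $\int|\Delta(w-u)|^2+2\int\Delta^2u\cdot(w-u)$. The constant in Rellich's inequality on $\R^n$ is $n^2(n-4)^2/16$, which is $225$ for $n=10$. By Plancherel's theorem, every compactly supported $f\in W^{2,2}$ therefore satisfies
\[
\int|\Delta f|^2\ge\int|\Delta_xf|^2+|\Delta_yf|^2\ge225\int(X^2+Y^2)|f|^2.
\]
So it is enough to prove that, for each $z\in\Omega$ and each point $w=\Psi(q',\sa,\sbb)\in N$,
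\begin{equation}\label{pointwise}
2\Delta^2u\cdot(w-u)\ge-210(X^2+Y^2)|w-u|^2.
\end{equation}

Put $\varsigma^2=|\sa-\hat x|^2+|\sbb-\hat y|^2$ and split
\[
\Delta^2u\cdot(w-u)=\Delta^2u\cdot\big(w-\Psi(q',\hat x,\hat y)\big)+g(q')-g(q).
\]
In the first term, the last two components of $\Psi$ contribute exactly
\[
-\tfrac{189}2L^2\big(X^2|\sa-\hat x|^2+Y^2|\sbb-\hat y|^2\big).
\]
Each other component contributes zero, or a coefficient bounded by $C'r^{-4}$ times one of $\hat x\cdot\sa-1$, $\hat y\cdot\sbb-1$ and $(\hat x\cdot\sa)(\hat y\cdot\sbb)-1$. These three numbers are at most $\varsigma^2$ in absolute value.

For the second term, $\nabla g(q)=0$ by \eqref{system}. Each component of $q$ has $\|\cdot\|_1\le C\delta$. Lemma \ref{block} then shows that, everywhere on $\T^3$, the Hessian of $g$ has operator norm at most
\[
65X^2+(C\delta+C'\kappa)r^{-4}\le70(X^2+Y^2).
\]
Altogether,
\[
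2\Delta^2u\cdot(w-u)\ge-(X^2+Y^2)\big((189L^2+C')\varsigma^2+70\dist_{\T^3}(q,q')^2\big).
\]
On the other hand, the three circle components and the last two components give
\[
|w-u|^2\ge L^2\varsigma^2+\frac{4(1-90\delta)}{\pi^2}\dist_{\T^3}(q,q')^2\ge L^2\varsigma^2+\frac13\dist_{\T^3}(q,q')^2.
\]
Thus \eqref{pointwise} holds once $21L^2\ge C'$.
\end{proof}

We now fix $\kappa$ and $L$. The target $N$ is then fixed, and only the initial values $(\sigma_0,\theta_0)$ remain free.

\subsection{Motion along the valley}
Over long intervals of $t$, the pair $(\bar\sigma,\bar\theta)$ moves down the gradient of $F$.

\begin{lem}\label{drift}
Let $\bw$ be a solution from Lemma \ref{exist}, let $t_*\in\R$, and put
\[
a=(\bar\sigma(t_*),\bar\theta(t_*)),\qquad\epsilon=e^{-A\bar\sigma(t_*)},\qquad T=\epsilon^{-1/4}.
\]
As $\epsilon\to0$, uniformly over all such solutions and all $t_*$, the oscillations of $\bar\sigma$ and $\bar\theta$ on $[t_*,t_*+T]$ tend to zero, and
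\begin{align*}
M_\sigma\big(\bar\sigma(t_*+T)-\bar\sigma(t_*)\big)&=-189\kappa T\big(\partial_\sigma F(a)+o(\epsilon)\big),\\
M_\theta\big(\bar\theta(t_*+T)-\bar\theta(t_*)\big)&=-189\kappa T\big(\partial_\theta F(a)+o(\epsilon)\big).
\end{align*}
Here $M_\theta$ is a positive constant, while $M_\sigma$ is positive and tends to zero with $\epsilon$.
\end{lem}
\begin{proof}
Put $\eta_*=\epsilon^{4/5}$, $d=T\eta_*=\epsilon^{11/20}$ and $\Lambda=1+|\tau|$. All estimates below are made in the shell $t_*\le t\le t_*+T$. By \eqref{osci}, \eqref{decay} and a continuity argument, $\eta\le C'\eta_*$ there, and $\bar\sigma,\bar\theta$ vary by at most $C'd$. Consequently
\begin{equation}\label{close}
\sum_{j=0}^4r^j|\nabla^j(q-q^a)|\le C'd\Lambda.
\end{equation}

Let $p$ be one of the components $\phi,\theta$ of $q$. Let $p^a$ be the same component of $q^a$, and put $\psi=p-p^a$. Let $\bar p$ stand for $\bar\sigma$ or $\bar\theta$, and $\partial F$ for $\partial_\sigma F$ or $\partial_\theta F$, respectively. Let $\zeta$ be the corresponding derivative of $p^a$, so that $\zeta=-\Phi'(\tau-\bar\sigma(t_*))$ or $\zeta=1$. Finally, let $\cJ$ be the linearization at $p^a$ of the left hand side of the equation for $p$ in \eqref{system}. Proposition \ref{landscape}(1) gives $\cJ\zeta=0$.

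By \eqref{Wsmall}, applied with $\xi=0$ and $\sigma$ constant, $W$ and its derivatives up to order four are $O(\eta_*)$ at $q^a$. By \eqref{close} they are $O(d\Lambda)$ at $q$. Hence $\Delta_1^2(W\circ q)=O(d\Lambda r^{-4})$, and Taylor's formula gives $\partial_pW(q)=\partial_pW(q^a)+O(d^2\Lambda^2)$. It follows that
\begin{equation}\label{lin}
\cJ\psi=-189\kappa X^2\,\partial_pW(q^a)+O(d^2\Lambda^3r^{-4}).
\end{equation}

Since $p^a$ is homogeneous, in the coordinates $(t,z/|z|)$ we have
\[
|z|^4\cJ=D^2-BD+\cJ_S,\qquad D=\partial_t^2-16\partial_t,
\]
where
\[
B=36-2\Delta_{\Sph^{19}}+|z|^2\big(\beta|\nabla p^a|^2+\gamma r^{-2}\big).
\]
The operators $B$ and $\cJ_S$ act on the sphere, do not depend on $t$, and are symmetric. Also $\cJ_S\zeta=0$.

Multiply \eqref{lin} by $|z|^4\zeta$ and integrate over $\Sph^{19}$ and over $[t_*,t_*+T]$. Integration by parts on the sphere produces no terms on $\Sigma$, because $\Sigma$ has codimension $10$. So the term with $\cJ_S$ vanishes, and the remaining terms on the left are derivatives in $t$. By \eqref{decay}, $|\partial_t^j\psi|\le C'\eta_*(|z|/r)^j$ for $1\le j\le3$, and $|B\zeta|\le C'(|z|/r)^2$. Every boundary term containing a $t$-derivative of $\psi$ is therefore $O(\eta_*)$. We obtain
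\[
16\int_{\Sph^{19}}\big(\psi(t_*+T,\cdot)-\psi(t_*,\cdot)\big)B\zeta=-189\kappa T\,\partial F(a)+O(\eta_*+Td^2).
\]
By \eqref{osci} and \eqref{decay},
\[
\psi(t_*+T,\cdot)-\psi(t_*,\cdot)=\big(\bar p(t_*+T)-\bar p(t_*)\big)\zeta+O(\eta_*\Lambda+d^2).
\]
Now $\eta_*=\epsilon^{4/5}=o(T\epsilon)$ and $d^2=\epsilon^{11/10}=o(\epsilon)$. This proves both formulas, with the coefficients $16\int\zeta B\zeta>0$. For $p=\theta$ the coefficient does not depend on $a$. For $p=\phi$ it tends to zero as $\bar\sigma(t_*)\to\infty$, by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\sigma_0$ large, and choose $\theta_0$ so that $\theta_0-2s_2\sigma_0$ is the midpoint of $I$. Let $u$ be the map given by Lemma \ref{exist}. By Lemma \ref{minimal} it is minimizing, and it is the only minimizer for its boundary values. Starting from $t_0=0$, define
\[
\sigma_j=\bar\sigma(t_j),\quad\theta_j=\bar\theta(t_j),\quad\alpha_j=\theta_j-2s_2\sigma_j,\quad\epsilon_j=e^{-A\sigma_j},\quad t_{j+1}=t_j+\epsilon_j^{-1/4}.
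\]

We show by induction that $\alpha_j\in I$ and $\theta_j\ge\theta_0$. These two properties imply $\sigma_j\ge\sigma_0-|I|/(2s_2)$. So, for large $\sigma_0$, all the terms $o(1)$ below are uniformly small. Lemma \ref{drift} and \eqref{gradF} give $|\alpha_{j+1}-\alpha_j|<|I|/4$ and
\begin{align}
\theta_{j+1}-\theta_j&=189\kappa\,\epsilon_j^{3/4}\,\frac{-\sin\alpha_j+o(1)}{M_\theta},\label{thetastep}\\
\alpha_{j+1}-\alpha_j&=189\kappa\,\epsilon_j^{3/4}\Big(\frac{2s_2\,(G(\alpha_j)+o(1))}{M_\sigma}+O(1)\Big).\label{alphastep}
\end{align}
Since $\sin\alpha<0$ on $I$, we have $\theta_{j+1}>\theta_j$. If $\alpha_j$ is within $|I|/4$ of the midpoint of $I$, then $\alpha_{j+1}\in I$. Otherwise $|G(\alpha_j)|$ is bounded away from zero. As $M_\sigma$ is small, \eqref{alphastep} then has the sign of $G(\alpha_j)$, so the step points toward the midpoint and again $\alpha_{j+1}\in I$. This completes the induction.

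Put $n_j=e^{A\theta_j/(2s_2)}$. Because $\alpha_j\in I$, the number $n_j$ is comparable to $1/\epsilon_j$. By \eqref{thetastep}, $n_{j+1}-n_j$ is comparable to $\epsilon_j^{-1/4}=t_{j+1}-t_j$. Summing, $n_j$ is comparable to $n_0+t_j$, and $t_j\to\infty$. Together with the oscillation bound in Lemma \ref{drift}, this gives
\[
\bar\theta(t)=\frac{2s_2}A\log t+O(1),\qquad\bar\sigma(t)=\frac1A\log t+O(1)\qquad\text{as }t\to\infty.
\]

In particular $\eta(t)\to0$. By \eqref{osci} and \eqref{decay},
\[
q(e^{-t}z)-\big(0,\bar\theta(t),v_0(z)\big)\to0\qquad\text{locally uniformly in }\Omega.
\]
Define
\[
u_\vartheta=\Psi\big((0,\vartheta,v_0),\hat x,\hat y\big),\qquad\vartheta(\rho)=\bar\theta(-\log\rho).
\]
The maps $u_\vartheta$ are homogeneous, and they are distinct because $\Psi$ is injective. The bounds on $r^j|\nabla^ju|$ are scale invariant. Hence $u(\rho\,\cdot)-u_{\vartheta(\rho)}\to0$ in $C^2_{\rm loc}(\Omega)$ and, by dominated convergence, in $W^{2,2}_{\rm loc}(\R^{20})$. Since $\vartheta(\rho)$ is continuous and tends to infinity, it takes every value in $\T$ along a sequence $\rho_i\to0$.
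\end{proof}

\begin{proof}[Proof of Corollary \ref{higher}]
Extend $u$ to $\R^{20}\times\R^{m-20}$ independently of the second factor. The extension is minimizing by Lemma \ref{minimal}. At each point of $\{0\}\times\R^{m-20}$, the extension of every $u_\vartheta$ is a tangent map.
\end{proof}

\end{document}
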